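\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\title{A Proof of Gaiotto's Positivity Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Gram--Schmidt biorthogonalization of polynomials for the complex weight $\exp(-|z|^2+W-\overline W)$ on $\CC^n$ is always possible and yields a positive definite inner product, for every $n$ and every quasi-homogeneous polynomial $W$. This was conjectured by D.~Gaiotto, and was proved by P.~Etingof for $n=1$ and in low degrees.
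\end{abstract}

\section{Introduction}

Let $V=\bigoplus_{N\ge0}V_N$ be a graded complex vector space with finite-dimensional components, and put $F_NV:=\bigoplus_{j\le N}V_j$. Call an operator $\phi$ on $V$ \emph{unipotent} if $(\phi-1)V_N\subset F_{N-1}V$ for all $N$. Following \cite{E}, we call a sesquilinear form $b$ on $V$ (linear in the first argument) \emph{filtered-nondegenerate} if it is nondegenerate on each $F_NV$. By Gram--Schmidt biorthogonalization, this happens exactly when there are unipotent operators $\phi_+$, $\phi_-$ such that the form
\[
\langle u,v\rangle:=b(\phi_+u,\phi_-v)
\]
is nondegenerate and makes the spaces $V_N$ pairwise orthogonal. The operators $\phi_\pm$ are then unique, and we refer to $\langle\,,\,\rangle$ as the \emph{graded form} of $b$. We say that $b$ is \emph{positive} if it is filtered-nondegenerate and its graded form is Hermitian and positive definite. A positive form need not itself be Hermitian.

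Now take $V=\CC[z_1,\dots,z_n]$, graded by assigning positive integer degrees $d_i$ to the variables $z_i$. Let $W\in V_d$ with $d\ge1$. Such a $W$ is called \emph{quasi-homogeneous}; the \emph{homogeneous case} is $d_1=\dots=d_n=1$. Set
\[
(P,Q)_W:=\frac1{\pi^n}\int_{\CC^n}P(z)\overline{Q(z)}\,\e^{-|z|^2+W(z)-\overline{W(z)}}\,\dd\lambda,\qquad I(W):=(1,1)_W,
\]
where $\dd\lambda$ is Lebesgue measure. These forms occur in Gaiotto's work on Landau--Ginzburg boundary conditions for 3d free hypermultiplets \cite[Sections 7.6 and 7.7]{G}. His conjecture about them is stated in \cite[Conjecture 1.1]{E} for the homogeneous case, and reads as follows.

\begin{Conjecture}\label{conj}
Let $W$ be quasi-homogeneous.
\begin{itemize}\itemsep=0pt
\item[$(i)$] The form $(\,,\,)_W$ is positive whenever it is filtered-nondegenerate.
\item[$(ii)$] It is always filtered-nondegenerate.
\end{itemize}
\end{Conjecture}

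In degree zero this is the inequality $I(W)>0$, which is \cite[Conjecture 1.2]{E}.

For homogeneous $W$ of degree at most $2$ the conjecture is a Gaussian computation. Etingof \cite{E} used total positivity to prove it for $n=1$, and hence for sums of powers of the coordinates. For arbitrary homogeneous $W$ he proved positivity on $F_{d-n}V$, which gives $I(W)>0$ when $n\le d$. The case $n=1$ was later studied by Felder and Hoppe \cite{FH} in connection with quantum minimal surfaces. We know of no further results for $n>1$. In particular, the sign of $I(W)$ seems to have been unknown for general cubic forms in four variables.

Our main result settles the conjecture.

\begin{Theorem}\label{t1}
The form $(\,,\,)_W$ is positive for every $n$ and every quasi-homogeneous $W$. In particular, $I(W)>0$.
\end{Theorem}

The proof occupies Section \ref{sec2}. Its starting point is the known positivity of the analogous integrals \emph{without} the factor $\e^{-|z|^2}$, which is a form of the Hodge--Riemann relations. We couple $W$ weakly to many auxiliary variables, so that integrating them out produces $\e^{-|z|^2}$ in the limit, as in the central limit theorem. This leads to part $(i)$. An a priori estimate then shows that $(i)$ implies $(ii)$.

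The same estimate gives a quantitative version of the inequality $I(W)>0$. Let
\[
\nu:=\frac{d_1+\dots+d_n}{d},\qquad \|W\|^2:=(W,W)_0.
\]

\begin{Theorem}\label{t2}
Let $W$ be quasi-homogeneous with no linear terms. Then, for $t>0$, the function $I(tW)$ is non-increasing and the function $t^{2\nu}I(tW)$ is non-decreasing. Moreover,
\[
I(W)\ge\tfrac12\big(1+2\|W\|^2\big)^{-\nu}.
\]
\end{Theorem}

We deduce this from Theorem \ref{t1} in Section \ref{sec3}.

\begin{Remark}\quad
\begin{itemize}\itemsep=0pt
\item[(1)] In the homogeneous case with $d\ge3$, the exponent $\nu=n/d$ cannot be lowered. Indeed, if $W$ has an isolated singularity, then $t^{2\nu}I(tW)$ has a finite limit as $t\to\infty$, by rescaling and Lemma \ref{contour} below.
\item[(2)] In \cite[Section 7.7]{G}, Gaiotto also considers mixed integrals, in which only some of the variables carry a Gaussian factor. These lie outside Conjecture \ref{conj}, and we do not treat them.
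\end{itemize}
\end{Remark}

\section{Proof of Theorem \ref{t1}}\label{sec2}

\subsection{Positive forms}
We first record some linear algebra. Orthogonality is always meant on both sides, and convergence of forms is pointwise.

\begin{Lemma}\label{lin}\quad
\begin{itemize}\itemsep=0pt
\item[$(i)$] If $b$, $b'$ are filtered-nondegenerate forms on $V$, $V'$, then so is $b\otimes b'$ on $V\otimes V'$. If in addition $b\otimes b'$ is positive and $b'(v,v)=1$ for some $v\in V'_0$, then $b$ is positive.
\item[$(ii)$] A form on an orthogonal direct sum of graded subspaces is positive if and only if it is positive on each summand.
\item[$(iii)$] Let $b_k\to b$, where $b$ is filtered-nondegenerate. Suppose that for each $N$ the form $b_k$ is positive on $F_NV$ for all large $k$. Then $b$ is positive.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The operators $\phi_\pm\otimes\phi'_\pm$ are unipotent and turn $b\otimes b'$ into the tensor product of the graded forms. Restricting this product to $V\otimes v$ gives the second claim.

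(ii) The Gram determinants multiply, and the operators $\phi_\pm$ are the direct sums of those of the summands.

(iii) On $F_NV$, the graded form is a continuous function on the open set of filtered-nondegenerate forms. So the graded form of $b$ is Hermitian and positive semidefinite. It is also nondegenerate.
\end{proof}

\subsection{An a priori estimate}\label{apriori}
Let $W$ be quasi-homogeneous, and write $W_i:=\partial_iW$. Let $\tau_N(t)$ be the Gram determinant of $(\,,\,)_{tW}$ in the monomial basis of $F_NV$. Let $T_W$ be the set of $t>0$ such that $\tau_N(t)\ne0$ for all $N$.

\begin{Lemma}\label{dense}
The set $T_W$ is dense in $(0,\infty)$.
\end{Lemma}

\begin{proof}
The substitution $z_i\mapsto t^{-d_i/d}z_i$ turns each entry of the Gram matrix into a power of $t$ times an integral against $\exp\big(-\sum_it^{-2d_i/d}|z_i|^2+W-\overline W\big)$. Hence $\tau_N$ is real analytic on $(0,\infty)$. It is continuous at $0$ and $\tau_N(0)>0$, so it has at most countably many zeros.
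\end{proof}

Suppose that $(\,,\,)_W$ is positive. For an operator $T$ on $V$, put $T^\pm:=\phi_\pm^{-1}T\phi_\pm$. Let $X_i$, $Y_i$ be the operators of multiplication by $z_i$, $W_i$. Adjoints and norms are taken with respect to the graded form.

For $n=1$, the identities of the next lemma appear in \cite[Sections 2 and 5]{FH}, where \eqref{comm} is the equation of a quantum minimal surface. For $n=1$ and $d=3$, they are combined in \cite{H} and \cite[Theorem 3.7]{FH} with a differential equation in the parameter to rule out degeneration. Proposition \ref{closed} below is in the same spirit.

\begin{Lemma}\label{string}
If $(\,,\,)_W$ is positive, then
\begin{gather}
z_i^\pm=X_i\mp Y_i^*,\qquad(\partial_i\pm W_i)^\pm=X_i^*\pm Y_i,\label{zpm}\\
[X_i^*,X_i]+[Y_i^*,Y_i]=1.\label{comm}
\end{gather}
Moreover, $\|X_i|_{V_N}\|^2\le\dim F_NV$. The same bound holds for $Y_i$ unless $W_i$ is a nonzero constant.
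\end{Lemma}

\begin{proof}
Integration by parts gives
\[
(z_iP,Q)_W=(P,(\partial_i-W_i)Q)_W,\qquad(P,z_iQ)_W=((\partial_i+W_i)P,Q)_W.
\]
So $z_i^\pm$ and $(\partial_i\mp W_i)^\mp$ are adjoint to each other. The form is invariant under $z_j\mapsto\e^{2\pi{\rm i}d_j/d}z_j$ ($1\le j\le n$), so $\phi_\pm$ preserve degrees modulo $d$. Therefore the homogeneous components of $z_i^\pm$ have degrees $d_i,d_i-d,d_i-2d,\dots$, and the first of them is $X_i$. Likewise, the components of $(\partial_i\mp W_i)^\mp$ have degrees $d-d_i,-d_i,-d_i-d,\dots$, and the first of them is $\mp Y_i$. Taking adjoints reverses degrees, so only the first two components in each list can be nonzero. This gives \eqref{zpm}.

Since $X_i$ commutes with $Y_i$, the relation $[(\partial_i+W_i)^+,z_i^+]=1$ becomes \eqref{comm}. Finally, any homogeneous operator $T$ of degree $e\ge0$ satisfies
\[
\tr_{F_NV}[T^*,T]=\sum_{N-e<j\le N}\tr_{V_j}T^*T.
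\]
This is non-negative, and it is at least $\|T|_{V_N}\|^2$ if $e>0$. The bounds follow by taking the trace of \eqref{comm} over $F_NV$.
\end{proof}

\begin{Proposition}\label{closed}
If $(\,,\,)_{tW}$ is positive for all $t\in T_W$, then $T_W=(0,\infty)$. In particular, $(\,,\,)_W$ is then positive.
\end{Proposition}

\begin{proof}
We have
\begin{equation}\label{deriv}
\tfrac{\dd}{\dd t}(P,Q)_{tW}=(WP,Q)_{tW}-(P,WQ)_{tW}.
\end{equation}
Fix $t\in T_W$ and use the above notation for the polynomial $tW$. Let $(e_a)$ be a homogeneous basis of $F_NV$ which is orthonormal for the graded form. The bases $(\phi_+e_a)$ and $(\phi_-e_a)$ are dual under $(\,,\,)_{tW}$, so
\[
\frac{\tau_N'(t)}{\tau_N(t)}=\sum_a\big(\langle W^+e_a,e_a\rangle-\langle e_a,W^-e_a\rangle\big),\qquad W^\pm=W(X_1\mp Y_1^*,\dots,X_n\mp Y_n^*).
\]
Thus $W^\pm$ is a fixed linear combination of words in the $X_i$ and $Y_i^*$. When such a word is applied to $e_a$, all intermediate vectors lie in $F_{N+d}V$. On this space, Lemma \ref{string} bounds $X_i$ and $Y_i^*$ independently of $t$, except when $W_i$ is constant, in which case $Y_i$ is the scalar $tW_i$.

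Hence for each $t_0>0$ there is a constant $C$ such that
\[
|\tau_N'(t)|\le C|\tau_N(t)|,\qquad t\in T_W\cap(0,t_0).
\]
By Lemma \ref{dense} and continuity, this holds on all of $[0,t_0]$. By Gronwall's inequality, $\tau_N$ either vanishes identically on $[0,t_0]$ or has no zeros there. Since $\tau_N(0)>0$, it has no zeros.
\end{proof}

\subsection{Oscillating integrals without the Gaussian factor}
From here until the end of Section \ref{homog}, all variables of our integrals have degree $1$, and $d\ge3$. Let $S=\CC[x_1,\dots,x_m]$. We call $U\in S_d$ \emph{nonsingular} if its partial derivatives $U_j$ vanish simultaneously only at $0$.

\begin{Definition}
A Lipschitz map $v\colon\CC^m\to\CC^m$ is \emph{admissible} for $U\in S_d$ if $|v(y)|\le|y|/2$ and, for some $c>0$,
\begin{equation}\label{adm}
\re\big(U(y+sv(y))-U(y-sv(y))\big)\ge cs|y|^d,\qquad y\in\CC^m,\quad0\le s\le1.
\end{equation}
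\end{Definition}

Dividing \eqref{adm} by $s$ and letting $s\to0$, we see that an admissible map can exist only for nonsingular $U$. Conversely, let $U$ be nonsingular and put $v(y)=\eta|y|^{2-d}\overline{\nabla U(y)}$. The left side of \eqref{adm} is then $2s\eta|y|^{2-d}|\nabla U(y)|^2+O(s^3\eta^3|y|^d)$, so $v$ is admissible for small $\eta>0$. A map admissible for $U$ is admissible, with a uniform constant $c$, for all polynomials in $S_d$ close to $U$.

Let $(x,\wt x)$ be coordinates on $\CC^m\times\CC^m$. Embed $\CC^m$ as the locus $\wt x=\overline x$, and extend $\dd\lambda$ to the holomorphic form $\bigwedge_j\frac{\rm i}2\dd x_j\wedge\dd\wt x_j$. For $Q\in S$, let $\wt Q$ be the polynomial in $\wt x$ which restricts to $\overline{Q(x)}$ on this locus. Let $\Gamma_v$ be the contour parametrized by
\[
y\mapsto\big(y-v(y),\,\overline{y+v(y)}\big),\qquad y\in\CC^m.
\]

\begin{Lemma}\label{contour}
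Let $v$ be admissible for $U$. For $P,Q\in S$ and $\delta>0$,
\begin{equation}\label{shift}
\int_{\CC^m}P\overline Q\,\e^{-\delta|x|^2+U-\overline U}\dd\lambda=\int_{\Gamma_v}P\wt Q\,\e^{-\delta x\cdot\wt x+U-\wt U}\dd\lambda.
\end{equation}
As $\delta\to0$, this tends to the absolutely convergent integral
\[
B_U(P,Q):=\int_{\Gamma_v}P\wt Q\,\e^{U-\wt U}\dd\lambda,
\]
which therefore does not depend on $v$.
\end{Lemma}

\begin{proof}
On $\Gamma_{sv}$, $0\le s\le1$, we have
\[
\re(x\cdot\wt x)=|y|^2-s^2|v(y)|^2\ge\tfrac34|y|^2,\qquad\re(U-\wt U)\le-cs|y|^d.
\]
The integrand is a closed form. Apply Stokes' theorem to the Lipschitz chain swept out by $0\le s\le1$ and by $y$ in a large ball. By the two estimates, the lateral boundary term tends to $0$ as the radius grows, which proves \eqref{shift}. The second estimate with $s=1$ gives dominated convergence as $\delta\to0$.
\end{proof}

The left side of \eqref{shift} shows that $B_U$ is invariant under the unitary transformations preserving $U$. It also shows that for a sum of polynomials in disjoint sets of variables, $B$ is the tensor product of their forms. Integrating by parts there and letting $\delta\to0$, we get
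\begin{equation}\label{ibp}
B_U((\partial_j+U_j)P,Q)=0=B_U(P,(\partial_j-U_j)Q).
\end{equation}
Since one contour serves all polynomials near $U$, the form $B_U$ is smooth in $U$. For $U'\in S_d$ and real $t$, differentiation under the integral gives
\begin{equation}\label{var}
\tfrac{\dd}{\dd t}\big|_{t=0}B_{U+tU'}(P,Q)=B_U(U'P,Q)-B_U(P,U'Q).
\end{equation}
Let $\mathcal J_U=(U_1,\dots,U_m)\subset S$ be the Jacobian ideal.

\begin{Example}\label{fermat}
For $m=1$ and $U=x^d$, symmetry gives $B_U(x^a,x^b)=0$ unless $a\equiv b\bmod d$. The substitution $w=x^d$ and the formula for the Fourier transform of a power of $|w|$ give
\[
B_U(x^a,x^a)=\frac\pi d\,\frac{\Gamma\big(\frac{a+1}d\big)}{\Gamma\big(1-\frac{a+1}d\big)}>0,\qquad0\le a\le d-2
\]
(compare \cite[Section 2.2]{E}). Hence for the Fermat polynomial $U=\sum_jx_j^d$, the monomials with all exponents at most $d-2$ are orthogonal and have positive norms. They span a complement to $\mathcal J_U$.
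\end{Example}

\subsection{The Hodge--Riemann relations}
The next proposition is the positivity property of 2d Landau--Ginzburg models. It is not new: it comes from the $tt^*$ geometry of Cecotti and Vafa \cite{CV}, and an argument by supersymmetric quantum mechanics is given in \cite[Section 7.7 and Appendices A--C]{G}. Since we need it in a precise form, we derive it from classical Hodge theory.

\begin{Proposition}\label{hodge}
Let $U$ be nonsingular, and let $E$ be a graded complement to $\mathcal J_U$ in $S$. Then $B_U$ is positive on $E$.
\end{Proposition}

We recall the facts that will be used. Let $m\ge3$. The nonsingular polynomials form a connected open subset $\mathcal U\subset S_d$. For $U\in\mathcal U$, let $Z_U\subset\mathbb P^{m-1}$ be the hypersurface $U=0$. Let $H_U$ be the primitive part of $H^{m-2}(Z_U,\CC)$, with its Hodge filtration $\mathcal F^\bullet$ and the form $\psi(\alpha,\alpha')=\int_{Z_U}\alpha\wedge\overline{\alpha'}$. Put $S':=\bigoplus_{p\ge1}S_{pd-m}$, and define $\omega_U\colon S'\to H_U$ by
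\[
\omega_U(P):=(-1)^p(p-1)!\,\operatorname{Res}\frac{P\,\Omega}{U^p},\qquad P\in S_{pd-m},
\]
where $\Omega$ is the contraction of $\dd x_1\wedge\dots\wedge\dd x_m$ with the Euler vector field.

\begin{itemize}
\item[(H1)] (Griffiths \cite{Gr}; see \cite[Vol.~II, Chapter 6]{V}.) The map $\omega_U$ sends $S_{pd-m}$ into $\mathcal F^{m-1-p}$ and induces an isomorphism $(S/\mathcal J_U)_{pd-m}\cong\mathcal F^{m-1-p}/\mathcal F^{m-p}$. It kills $(\partial_j+U_j)P$ for $P\in S_{pd-m+1}$; this is the formula for reducing the order of the pole. The Gauss--Manin derivative of $\omega_U(P)$ in the direction $U'\in S_d$ is $\omega_U(U'P)$.
\item[(H2)] (Lefschetz; see \cite[Vol.~II, Section 3.2]{V}.) The complex local system $(H_U)$ on $\mathcal U$ is irreducible. Indeed, the vanishing cycles span $H_U$ and are conjugate up to sign under monodromy. A nonzero invariant subspace pairs nontrivially with one of them, and so contains it by the Picard--Lefschetz formula.
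\item[(H3)] (Hodge--Riemann relations \cite[Vol.~I, Section 6.3]{V}.) The Hodge decomposition of $H_U$ is $\psi$-orthogonal. On $H_U^{m-1-p,p-1}$, the form $\psi$ is a positive definite Hermitian form times a constant $\gamma_p\ne0$ that depends only on $m$ and $p$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{hodge}]
First let $m\ge3$. We show that $B_U$ is positive on $E':=E\cap S'$, which we may assume to be nonzero.

The kernel of $\omega_U$ is spanned by the elements $(\partial_j+U_j)P$ of (H1). Indeed, the top component of an element of the kernel lies in $\mathcal J_U$, so its degree can be lowered by subtracting such elements.

Let $\sigma$ act on $S_{pd-m}$ by $(-1)^p$, and put $h_U(P,Q):=B_U(P,\sigma Q)$ for $P,Q\in S'$. For $P\in S_{pd-m+1}$ we have $\sigma(\partial_j+U_j)P=(-1)^p(\partial_j-U_j)P$. So by \eqref{ibp}, $h_U$ descends to $H_U$. Since $\sigma$ anticommutes with multiplication by $U'\in S_d$, formula \eqref{var} becomes
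\[
\tfrac{\dd}{\dd t}\big|_{t=0}h_{U+tU'}(P,Q)=h_U(U'P,Q)+h_U(P,U'Q).
\]
By (H1), this says that $h$ is flat for the Gauss--Manin connection. The form $\psi$ is flat and nondegenerate. By (H2) and Schur's lemma, $h_U=\kappa\psi$ with $\kappa\in\CC$ independent of $U$. The Hodge numbers $\dim E_{pd-m}$ are also independent of $U$, so $\kappa\ne0$ by Example \ref{fermat}.

By (H1), $\omega_U$ identifies $E'$ with $H_U$, and the degree filtration with the Hodge filtration. By (H3), $h_U$ is filtered-nondegenerate on $E'$, and its graded form on $E_{pd-m}$ is $\kappa\gamma_p$ times a positive definite Hermitian form. If $\phi_\pm$ are the Gram--Schmidt operators of $h_U$, then $\phi_+$ and $\sigma\phi_-\sigma$ are those of $B_U$. Thus the same statements hold for $B_U$, with the constants $(-1)^p\kappa\gamma_p$. These constants depend neither on $U$ nor on $E$. By Example \ref{fermat}, they are positive whenever $E_{pd-m}\ne0$. So $B_U$ is positive on $E'$.

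Now let $m$ be arbitrary. By $\ZZ/d$-invariance, $E$ is the orthogonal sum of the spaces $E^{(\ell)}:=\bigoplus_{j\equiv\ell}E_j$, $\ell\in\ZZ/d$. Given $\ell$, choose $r\ge2$ with $\ell+m+r\equiv0\bmod d$, and put $\widehat U:=U+y_1^d+\dots+y_r^d$. A graded complement to $\mathcal J_{\widehat U}$ is
\[
\widehat E:=\bigoplus_{0\le a_1,\dots,a_r\le d-2}E\,y_1^{a_1}\cdots y_r^{a_r}.
\]
By Example \ref{fermat}, this sum is orthogonal, and $B_{\widehat U}$ restricts on $E$ to a positive multiple of $B_U$. So $E^{(\ell)}$ is an orthogonal graded summand of $\widehat E'$. The result follows from the first part and Lemma~\ref{lin}(ii).
\end{proof}

\begin{Corollary}\label{inv}
Let $G$ be a finite group of unitary transformations preserving a nonsingular $U$. Let $A$ be a graded space, and let $\iota\colon A\to S^G$ be a degree-preserving linear map which induces a surjection $A\to(S/\mathcal J_U)^G$. If the form $B_U(\iota a,\iota a')$ is nondegenerate on $F_NA$, then it is positive on $F_NA$.
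\end{Corollary}

\begin{proof}
The space $K:=\sum_l(\partial_l+U_l)S$ is $G$-stable, and it lies in the left kernel of $B_U$ by \eqref{ibp}. We have $\sum_lU_lP_l\equiv-\sum_l\partial_lP_l\bmod K$. Averaging over $G$, we get
\[
S_j^G\cap\mathcal J_U\subset S_{j-d}^G+K.
\]
By induction on $j$, it follows that $F_jS^G\subset\iota(F_jA)+K$.

Suppose that $0\ne a\in A_j$, $j\le N$, and $\iota a\in\mathcal J_U$. Then $\iota(a-a')\in K$ for some $a'\in F_{j-1}A$, which contradicts nondegeneracy. So $\iota$ identifies $F_NA$ with $F_NE^+$ for some graded complement $E^+$ to $\mathcal J_U\cap S^G$ in $S^G$. Choose a graded subspace $E^-$ in the kernel of the averaging operator such that $E^+\oplus E^-$ is a complement to $\mathcal J_U$. This sum is orthogonal by $G$-invariance, so Proposition \ref{hodge} and Lemma \ref{lin}(ii) apply.
\end{proof}

\subsection{The Gaussian factor as a limit}\label{limit}
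Let $W\in\CC[z_1,\dots,z_n]$ be homogeneous of degree $d\ge3$ and nonsingular. For $x\in\CC^{d-1}$, put
\[
D(x):=x_1^d+\dots+x_{d-1}^d,\qquad g(x):=x_1\cdots x_{d-1},\qquad\mu_{a,b}:=\frac{B_D(g^a,g^b)}{B_D(1,1)}.
\]
By Example \ref{fermat},
\begin{equation}\label{mom}
\mu_{a,b}=0\ \text{ unless }a\equiv b\bmod d,\qquad\mu_{a,a}>0\ \text{ for }0\le a\le d-2.
\end{equation}
For $k\ge1$, introduce vector variables $x_{ij}\in\CC^{d-1}$, where $1\le i\le n$ and $1\le j\le k$. Define a homogeneous polynomial of degree $d$ by
\[
U^{(k)}:=W(z)+\sum_{i=1}^n\sum_{j=1}^k\big(D(x_{ij})+\varepsilon_kz_i\,g(x_{ij})\big),\qquad\varepsilon_k:=(\mu_{1,1}k)^{-1/2}.
\]
The point of this scaling is that $k\varepsilon_k^2$ is constant, while $k\varepsilon_k^d\to0$.

Fix admissible maps $v_W$ and $v_D$ for $W$ and $D$. Below, $c$, $C$, $C'$ denote positive constants independent of $k$, which may change from line to line.

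\begin{Lemma}\label{product}
For large $k$, the map $(z,(x_{ij}))\mapsto(v_W(z),(v_D(x_{ij})))$ is admissible for $U^{(k)}$. In particular, $U^{(k)}$ is nonsingular.
\end{Lemma}

\begin{proof}
By the mean value theorem, the term $\varepsilon_kz_ig(x_{ij})$ changes the left side of \eqref{adm} by at most $Cs\varepsilon_k|z||x_{ij}|^{d-1}$. Let $c$ be a constant in \eqref{adm} valid for both $W$ and $D$. By Young's inequality,
\[
C\varepsilon_k|z||x_{ij}|^{d-1}\le\tfrac c2|x_{ij}|^d+C'\varepsilon_k^d|z|^d.
\]
So the left side of \eqref{adm} for $U^{(k)}$ is at least $s\big((c-C'nk\varepsilon_k^d)|z|^d+\frac c2\sum_{i,j}|x_{ij}|^d\big)$. This suffices, since $k\varepsilon_k^d\to0$.
\end{proof}

The Jacobian ring of $U^{(k)}$ grows with $k$, so we cut it down by symmetry. Let $G_0$ be the group of diagonal matrices of size $d-1$ and determinant $1$ whose diagonal entries are $d$-th roots of unity. The group $G_k:=(G_0^k\rtimes\mathfrak S_k)^n$ acts on the variables $x_{ij}$, with the $i$-th copy of the symmetric group $\mathfrak S_k$ permuting $x_{i1},\dots,x_{ik}$. It fixes $z$ and preserves $U^{(k)}$.

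Let $R:=\CC[w_2,\dots,w_{d-2}]$ with $\deg w_r=r(d-1)$; for $d=3$ this means $R=\CC$. Let $A:=\CC[z]\otimes R^{\otimes n}$, and write $w_{i,r}$ for the generators of the $i$-th copy of $R$. Define a graded algebra homomorphism $\iota_k\colon A\to\CC[z,x]^{G_k}$ by
\[
\iota_k(z_i):=z_i,\qquad\iota_k(w_{i,r}):=k^{-1/2}p_{i,r},\qquad\text{where}\quad p_{i,r}:=\sum_{j=1}^kg(x_{ij})^r.
\]

\begin{Lemma}\label{onto}
The map $\iota_k$ induces a surjection of $A$ onto the $G_k$-invariants of $\CC[z,x]/\mathcal J_{U^{(k)}}$.
\end{Lemma}

\begin{proof}
Fix $i$, $j$, and write $x_1,\dots,x_{d-1}$ for the coordinates of $x_{ij}$. A monomial in them is $G_0$-invariant exactly when all its exponents are congruent modulo $d$. So the $G_0$-invariants are generated by $g$ and the $x_a^d$. In the Jacobian ring we have
\[
x_a^{d-1}=\theta_i\prod_{b\ne a}x_b,\qquad\theta_i:=-\varepsilon_kz_i/d.
\]
Multiplying by $x_a$ gives $x_a^d=\theta_ig$. Multiplying all $d-1$ relations together gives $g^{d-1}=\theta_i^{d-1}g^{d-2}$.

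By the first of these consequences, the $G_0^{nk}$-invariants of the Jacobian ring are generated by the $z_i$ and the $g(x_{ij})$. Averaging over $\mathfrak S_k^n$, we see that the $G_k$-invariants are generated by the $z_i$ and the power sums $p_{i,r}$, $r\ge1$. The second consequence gives $p_{i,r}=\theta_i^{d-1}p_{i,r-1}$ for $r\ge d-1$. Finally, the relation $\partial U^{(k)}/\partial z_i=0$ gives $p_{i,1}=-W_i(z)/\varepsilon_k$.
\end{proof}

Next we describe the limiting form on $R$. Consider monomials $M=w_{r_1}\cdots w_{r_p}$ and $M'=w_{r_{p+1}}\cdots w_{r_{p+q}}$. For $L\subset\{1,\dots,p+q\}$, put
\[
a(L):=\sum_{l\in L,\ l\le p}r_l,\qquad b(L):=\sum_{l\in L,\ l>p}r_l.
\]
Define a sesquilinear form $\beta$ on $R$ by Wick's rule
\[
\beta(M,M'):=\sum_{\Pi}\prod_{L\in\Pi}\mu_{a(L),b(L)},
\]
where $\Pi$ runs over the partitions of $\{1,\dots,p+q\}$ into pairs. In particular, $\beta(1,1)=1$.

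Let $\beta_0$ be the same sum restricted to the partitions in which every pair joins an index $\le p$ to an index $>p$. By \eqref{mom}, the monomials are $\beta_0$-orthogonal with positive norms. Accounting for the other pairs, we find $\beta(M,M')=\beta_0(\e^{\Delta_+}M,\e^{\Delta_-}M')$, where
\[
\Delta_+:=\tfrac12\sum_{r,r'}\mu_{r+r',0}\,\partial_{w_r}\partial_{w_{r'}},\qquad\Delta_-:=\tfrac12\sum_{r,r'}\overline{\mu_{0,r+r'}}\,\partial_{w_r}\partial_{w_{r'}}.
\]
The operators $\e^{\Delta_\pm}$ are unipotent, so $\beta$ is positive.

\begin{Proposition}\label{clt}
As $k\to\infty$, the forms
\[
b_k(a,a'):=\pi^{-n}B_D(1,1)^{-nk}\,B_{U^{(k)}}(\iota_ka,\iota_ka')
\]
on $A$ converge to $(\,,\,)_W\otimes\beta^{\otimes n}$.
\end{Proposition}

\begin{proof}
For $u,\wt u\in\CC$, put $\rho:=|u|+|\wt u|$ and
\[
f_{a,b}(u,\wt u):=\frac1{B_D(1,1)}\int_{\Gamma_{v_D}}g^a\,\wt g^{\,b}\,\e^{ug-\wt u\wt g+D-\wt D}\dd\lambda=\sum_{l,l'\ge0}\mu_{a+l,b+l'}\frac{u^l(-\wt u)^{l'}}{l!\,l'!}.
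\]
The real part of the exponent is at most $C\rho|y|^{d-1}-c|y|^d\le C'\rho^d-\frac c2|y|^d$. Hence $f_{a,b}$ is entire and $|f_{a,b}|\le C\e^{C\rho^d}$, with $C$ depending on $a$, $b$.

Write $f:=f_{0,0}$. By \eqref{mom}, near the origin we have
\[
f=1-\mu_{1,1}u\wt u+O(\rho^3),\qquad f_{r,0},\,f_{0,r}=O(\rho^2)\quad(2\le r\le d-2).
\]
The last estimate holds because none of $r-1$, $r$, $r+1$ is divisible by $d$. Combining these with the growth bound, we obtain for all $u$, $\wt u$
\begin{equation}\label{fb}
|f|\le\e^{C(\rho^2+\rho^d)},\qquad|f_{r,0}|,\,|f_{0,r}|\le C\rho^2\e^{C\rho^d}\quad(2\le r\le d-2).
\end{equation}

Let $a=P\otimes M_1\otimes\dots\otimes M_n$ and $a'=Q\otimes M'_1\otimes\dots\otimes M'_n$, where $M_i$, $M_i'$ are monomials. By Lemma \ref{product}, we may compute $B_{U^{(k)}}$ on the product contour $\Gamma_{v_W}\times(\Gamma_{v_D})^{nk}$, where the integral converges absolutely. Integrating over the $x_{ij}$ first, we get
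\begin{equation}\label{bk}
b_k(a,a')=\frac1{\pi^n}\int_{\Gamma_{v_W}}P\wt Q\,\e^{W-\wt W}\prod_{i=1}^n\Psi_k(M_i,M'_i;z_i,\wt z_i)\,\dd\lambda.
\end{equation}
Here, for monomials $M$, $M'$ as above and $k\ge p+q$,
\[
\Psi_k(M,M';\zeta,\wt\zeta)=\sum_\Pi\frac{k(k-1)\cdots(k-|\Pi|+1)}{k^{|\Pi|}}\,f^{\,k-|\Pi|}\prod_{L\in\Pi}k^{1-|L|/2}f_{a(L),b(L)},
\]
with all functions evaluated at $(\varepsilon_k\zeta,\varepsilon_k\wt\zeta)$. The sum is over all set partitions $\Pi$ of $\{1,\dots,p+q\}$. It arises by expanding the $p+q$ power sums and recording which of the summation indices $j$ coincide.

Let $k\to\infty$ with $\zeta$, $\wt\zeta$ fixed. Then $f^{\,k-|\Pi|}\to\e^{-\zeta\wt\zeta}$. The factor attached to a block $L$ tends to $\mu_{a(L),b(L)}$ if $|L|=2$, and to $0$ if $|L|\ge3$. If $|L|=1$, it is $O(k^{-1/2})$ by \eqref{fb}. Thus
\[
\Psi_k(M,M';\zeta,\wt\zeta)\to\e^{-\zeta\wt\zeta}\beta(M,M').
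\]
Put $\Lambda:=|z|+|\wt z|$. On $\Gamma_{v_W}$ we have $|\e^{W-\wt W}|\le\e^{-c\Lambda^d}$. So by \eqref{fb} and the growth bound for $f_{a,b}$, the integrand of \eqref{bk} is bounded by
\[
C(1+\Lambda)^C\exp\big(C\Lambda^2+Ck^{1-d/2}\Lambda^d-c\Lambda^d\big).
\]
Since $d\ge3$, dominated convergence applies for large $k$. We conclude that
\[
b_k(a,a')\to\prod_{i=1}^n\beta(M_i,M_i')\cdot\frac1{\pi^n}\int_{\Gamma_{v_W}}P\wt Q\,\e^{-z\cdot\wt z+W-\wt W}\dd\lambda.
\]
The last factor equals $(P,Q)_W$, by \eqref{shift} with $\delta=1$.
\end{proof}

\subsection{The homogeneous case}\label{homog}

\begin{Proposition}\label{hom}
The form $(\,,\,)_W$ is positive for every homogeneous $W$ of degree $d\ge3$.
\end{Proposition}

\begin{proof}
Suppose first that $W$ is nonsingular and that $(\,,\,)_W$ is filtered-nondegenerate. By Lemma~\ref{lin}(i), the form $b:=(\,,\,)_W\otimes\beta^{\otimes n}$ is filtered-nondegenerate. Fix $N$. By Proposition~\ref{clt}, $b_k$ is nondegenerate on $F_NA$ for large $k$. It is then positive on $F_NA$, by Lemmas \ref{product} and \ref{onto} and Corollary \ref{inv}. So $b$ is positive by Lemma \ref{lin}(iii), and $(\,,\,)_W$ is positive by Lemma \ref{lin}(i).

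If $W$ is any nonsingular polynomial, this applies to $tW$ for all $t\in T_W$. Hence $(\,,\,)_W$ is positive by Proposition \ref{closed}.

Finally, let $W$ be arbitrary and $t\in T_W$. Since $tW$ is a limit of nonsingular polynomials, $(\,,\,)_{tW}$ is positive by Lemma \ref{lin}(iii). A second application of Proposition \ref{closed} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Let $W$ be quasi-homogeneous. Multiplying $d$ and all the $d_i$ by $3$ only renumbers the filtration, so we may assume that $d\ge3$. We reduce to Proposition \ref{hom} by the ordinary central limit theorem.

Let now $A:=\CC[y_{i,r}\colon1\le i\le n,\ r\ge1]$ with $\deg y_{i,r}=r$. Identifying $z_i$ with $y_{i,d_i}$, write $A=V\otimes A'$, where $A'$ is the polynomial ring in the remaining variables. Take scalar variables $x_{ij}$ of degree $1$, where $1\le i\le n$ and $1\le j\le k$. Define a graded homomorphism
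\[
\jmath_k\colon A\to\CC[x]^{\mathfrak S_k^n},\qquad\jmath_k(y_{i,r}):=(r!\,k)^{-1/2}\sum_{j=1}^kx_{ij}^r.
\]
By the theory of symmetric functions, it is bijective in degrees at most $k$.

The polynomial $\jmath_kW$ is homogeneous of degree $d$, so $(\,,\,)_{\jmath_kW}$ is positive on $\CC[x]$ by Proposition~\ref{hom}. This form is $\mathfrak S_k^n$-invariant, so the invariants are an orthogonal graded summand. Thus the form $(\jmath_ka,\jmath_ka')_{\jmath_kW}$ is positive on $F_NA$ whenever $k\ge N$.

Regard the $x_{ij}$ as independent standard complex Gaussian variables, so that
\[
(\jmath_ka,\jmath_ka')_{\jmath_kW}=\mathbb E\Big[\jmath_ka\cdot\overline{\jmath_ka'}\cdot\e^{\jmath_kW-\overline{\jmath_kW}}\Big].
\]
A standard complex Gaussian $x$ satisfies $\mathbb E[x^r]=\mathbb E[x^rx^s]=0$ and $\mathbb E[x^r\overline x^s]=r!\,\delta_{rs}$ for $r,s\ge1$. By the central limit theorem, any finite set of the variables $\jmath_k(y_{i,r})$ converges in law to independent standard complex Gaussians. Each of their moments is bounded uniformly in $k$, so expectations of continuous functions of polynomial growth converge too.

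Since $|\e^{W-\overline W}|=1$, our forms on $A$ therefore converge to $(\,,\,)_W\otimes(\,,\,)_0$, where $(\,,\,)_0$ is the Gaussian inner product on $A'$. By Lemma \ref{lin}(i) and (iii), $(\,,\,)_W$ is positive whenever it is filtered-nondegenerate. This applies to $tW$ for every $t\in T_W$, and Proposition \ref{closed} gives Theorem~\ref{t1}.\qed

\section{Proof of Theorem \ref{t2}}\label{sec3}
By Theorem \ref{t1}, we may apply Lemma \ref{string} to $tW$ for any $t>0$. We have $\phi_\pm1=1$, so $\langle1,1\rangle=I(tW)$. Euler's identity can be written as
\[
\pm td\,W=\sum_id_i\,z_i(\partial_i\pm tW_i)1.
\]
Using \eqref{zpm} and $X_i^*1=0$, we get
\begin{align*}
td\,(W,1)_{tW}&=\sum_id_i\langle(X_i-Y_i^*)(X_i^*+Y_i)1,1\rangle=-\sum_id_i\langle Y_i1,Y_i1\rangle,\\
-td\,(1,W)_{tW}&=\sum_id_i\langle1,(X_i+Y_i^*)(X_i^*-Y_i)1\rangle=-\sum_id_i\langle Y_i1,Y_i1\rangle.
\end{align*}
As $W$ has no linear terms, Lemma \ref{string} with $N=0$ gives $0\le\langle Y_i1,Y_i1\rangle\le I(tW)$. Hence, by \eqref{deriv},
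\[
-2\nu I(tW)\le t\tfrac{\dd}{\dd t}I(tW)\le0.
\]
This proves both monotonicity statements.

For the lower bound, let $z$ be a standard complex Gaussian vector. Since $\mathbb E[W^2]=0$, we have $\mathbb E[(\operatorname{Im}W)^2]=\frac12\|W\|^2$. As $I(tW)$ is real, it follows that
\[
I(tW)=\mathbb E[\cos(2t\operatorname{Im}W)]\ge1-t^2\|W\|^2.
\]
Take $t=(1+2\|W\|^2)^{-1/2}\le1$. Then $I(tW)\ge\frac12$, and monotonicity gives
\[
I(W)\ge t^{2\nu}I(tW)\ge\tfrac12\big(1+2\|W\|^2\big)^{-\nu}.
\]
Theorem \ref{t2} is proved.\qed

\begin{thebibliography}{9}
\bibitem{CV} Cecotti S., Vafa C., Topological--anti-topological fusion, \emph{Nuclear Phys.~B} \textbf{367} (1991), 359--461.

\bibitem{E} Etingof P., On some special cases of Gaiotto's positivity conjecture, \emph{SIGMA} \textbf{20} (2024), 063, 8~pages, arXiv:2402.17174.

\bibitem{FH} Felder G., Hoppe J., Orthogonal polynomials with complex densities and quantum minimal surfaces, \emph{SIGMA} \textbf{21} (2025), 103, arXiv:2504.06197.

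\bibitem{G} Gaiotto D., Sphere quantization of Higgs and Coulomb branches and analytic symplectic duality, arXiv:2307.12396.

\bibitem{Gr} Griffiths P.A., On the periods of certain rational integrals. I, II, \emph{Ann. of Math.} \textbf{90} (1969), 460--495, 496--541.

\bibitem{H} Hoppe J., Quantum states from minimal surfaces, arXiv:2502.18422.

\bibitem{V} Voisin C., Hodge theory and complex algebraic geometry. I, II, \emph{Cambridge Stud. Adv. Math.}, Vols.~76, 77, Cambridge University Press, Cambridge, 2002, 2003.
\end{thebibliography}

\end{document}
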